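# Gradient interfaces with an arbitrary convex potential: smooth surface tension, Gaussian free field limit, and localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $\nabla\varphi$ model on the torus in dimension $d\ge2$, with any even convex potential and any admissible tilt. We prove that the surface tension is $C^\infty$ with positive definite Hessian. The field converges to the Gaussian free field determined by that Hessian, and its height variances have the same order as in the Gaussian model. The potential may have kinks, flat pieces, linear growth or hard walls. In particular, uniformly random real-valued Lipschitz functions are localized in every dimension $d\ge3$.

## 1. Introduction

Let $V:\mathbb R\to[0,\infty]$ be even and convex, with $V(0)=0$ and $0<\int e^{-V}<\infty$. We may take $V$ lower semicontinuous. Put $b=\sup\{z:V(z)<\infty\}\in(0,\infty]$. Examples are $|z|^p$ for $p\ge1$, and the *hammock potential*, which is $0$ on $[-1,1]$ and $\infty$ elsewhere.

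Let $\mathbb T=(\mathbb Z/N\mathbb Z)^d$, $d\ge2$, with graph distance $|x-y|$. For an edge $e=(x,x+\mathbf e_i)$, with *tail* $x$, and a tilt $\xi\in(-b,b)^d$, put
$$\nabla\varphi(e)=\varphi_{x+\mathbf e_i}-\varphi_x,\qquad z_e=\xi_i+\nabla\varphi(e),\qquad H(\varphi)=\sum_eV(z_e).$$
Let $\mu_{N,\xi}$ be the probability measure proportional to $e^{-H}$ on mean-zero functions, and let
$$\sigma_N(\xi)=-N^{-d}\log Z_N,\qquad Z_N=\int_{\varphi_0=0}e^{-H}\,d\varphi .$$

**Theorem.** *For every such $V$ and every $d\ge2$ the following hold.*

**(A)** *The surface tension $\sigma=\lim_N\sigma_N$ is $C^\infty$ on $(-b,b)^d$, and $D^2\sigma$ is positive definite at every point.*

**(B)** *Let $\xi\in(-b,b)^d$ and let $g:\mathbb R^d/\mathbb Z^d\to\mathbb R$ be continuous. Under $\mu_{N,\xi}$, the variable $N^{-1-d/2}\sum_xg(x/N)\varphi_x$ converges in law to a centered Gaussian with variance*
$$\sum_{n\in\mathbb Z^d\setminus\{0\}}\frac{|\hat g(n)|^2}{4\pi^2\,n\cdot D^2\sigma(\xi)\,n}.$$

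**(C)** *Uniformly in $N$ and $x\ne y$, and locally uniformly in $\xi$,*
$$\operatorname{Var}_{\mu_{N,\xi}}(\varphi_x-\varphi_y)\asymp\begin{cases}\log(1+|x-y|),&d=2,\\ 1,&d\ge3.\end{cases}$$

### Previous results

*Surface tension.* Armstrong and Wu [AW1] proved $\sigma\in C^{2,\beta}$, and identified $D^2\sigma$ with the coefficient of the scaling limit, when $0<c\le V''\le C$ and $V''$ is Hölder. Armstrong and Dario [AD] obtained $C^2$ without the Hölder assumption. Higher regularity was known in perturbative regimes [AKM]. The introduction of [AW1] records the conjecture that $\sigma\in C^\infty$, and Sheffield's stronger conjecture [Sh, §10.1.1] that no regularity of $V$ is needed. Part (A) proves both, and also removes uniform convexity.

*Scaling limit.* For uniformly convex potentials the limit is due to Naddaf–Spencer [NS], Giacomin–Olla–Spohn [GOS] and Miller [Mi]. Extensions cover potentials with $V''\ge c$ [AT], Gaussian mixtures [BS], the continuous solid-on-solid model [AW2], and small nonconvex perturbations [AK]. Recently Buchholz, Cotar and Schweiger [BCS] treated zero tilt and possibly nonconvex potentials with bounded $V''$ and $V'(z)\ge\alpha z$ for $z\ge0$.

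*Localization.* Brascamp, Lieb and Lebowitz [BLL] conjectured bounded fluctuations in $d\ge3$ for general potentials, and proved this under uniform convexity. Magazinov and Peled [MP] proved it on the torus at zero tilt when $V''>0$ almost everywhere. See [BFL, D, Se] for other classes, and [MiP] for the planar lower bound at zero tilt. None of these upper bounds covers the hammock potential. Part (C) settles the convex case of the conjecture on the torus.

We treat periodic boundary conditions only, and we make no claim about analyticity.

### Method

We add independent Gaussian noise to the field, as in one step of the Polchinski flow. This changes neither the surface tension nor the scaling limit. The new Hamiltonian is smooth, and its Hessian is a graph Laplacian with bounded, random, long-range conductances.

Sections 2–5 show that this Laplacian is uniformly elliptic above the scale $N^{o(1)}$. The starting point is a Peierls estimate that does not use reflection positivity. Sections 6–7 prove a Hölder estimate for the linearized Langevin dynamics and improve it, by Gaussian concentration, to a Lipschitz estimate with loss $N^{o(1)}$. We can then differentiate the dynamics in $\xi$ any number of times, in the spirit of [AFK, AD]. Interpolation removes the loss.

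### Conventions and standard facts

Constants depend on $d$, $V$ and a compact set of tilts, and $N$ is large. We write $(f,g)$ for the $\ell^2$ product, $\Pi$ for the projection onto mean-zero functions, and $\partial_x=\partial/\partial\varphi_x$.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(N^{-n})$ for all $n$. We write $X\prec a$ if $\|X\|_{L^p}\le C_{p,\varepsilon}N^\varepsilon a$ for all $p<\infty$ and $\varepsilon>0$. A variable is *negligible* if it is $\prec N^{-n}$ for all $n$. The letter $\Xi$ denotes a variable with $\Xi\prec1$, which may change from line to line.

These bounds are preserved by products, conditional expectations, and maxima over polynomially many indices. All variables to which we apply them have polynomially bounded moments, so it suffices to bound them w.o.p.

We use the following facts.

**(F1)** A real log-concave variable has comparable moments and exponential tails. Its standard deviation is comparable to the reciprocal of its maximal density, and to any fixed interquantile range.

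**(F2)** (Brascamp–Lieb [BL, Theorems 4.1 and 4.2].) Let $U$ be smooth and uniformly convex. Under $e^{-U}$, with $|F|_*=\sup_vDF[v]/D^2U[v,v]^{1/2}$, we have $\operatorname{Var}F\le\mathbb E|F|_*^2$. Applying this to powers gives $\|F-\mathbb EF\|_p\le C_p\||F|_*\|_p$ for $p\ge2$. If a linear functional $X$ has density $e^{-w}$, then
$$w''(X)\ge\mathbb E\big[\min\{D^2U[v,v]:X(v)=1\}\,\big|\,X\big].$$

**(F3)** (Kesten; see [T].) Call sites of $\mathbb Z^d$ $*$-adjacent if their $\ell^\infty$ distance is $1$. Let $\mathcal C$ be finite and $*$-connected. The sites of the unbounded component of $\mathcal C^c$ that are $*$-adjacent to $\mathcal C$ form a connected set.

## 2. Regularization and a Peierls estimate

Let $\Lambda=N^{10d}$ and $V^\flat(z)=\inf_y\{V(y)+\Lambda|z-y|\}$. Let $W$ be the sum of $z^2/\Lambda$ and an even mollification of $V^\flat$ at scale $\Lambda^{-2}$. Then
$$0\le W-V^\flat\le\frac{1+z^2}\Lambda,\qquad W''\ge\Lambda^{-1},\qquad|W^{(k)}|\le N^{C_k}\quad(k\ge2).$$
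Uniformly in $N$, we have $V^\flat\ge c|z|-C$, and $W,W'$ are bounded on compact subsets of $(-b,b)$.

For $U\in\{V^\flat,W\}$, compare the tangent at $z$ with the values $U(\xi_i\pm c)$. This gives
$$(z-\xi_i)U'(z)\ge U(z)+c|U'(z)|-C.\tag{2.1}$$
In the model with potential $U$, integration by parts gives $\sum_e\mathbb E[\nabla\varphi(e)U'(z_e)]=N^d-1$. By translation invariance and (F1),
$$\mathbb E\big[|U'(z_e)|+z_e^2\big]\le C.\tag{2.2}$$

**Lemma 1.** *The models with potentials $V$ and $W$ are at total variation distance $O(N^{-9d})$, and their values of $\log Z_N$ differ by $O(N^{-9d})$.*

*Proof.* Both Boltzmann weights are at most that of $V^\flat$. So it suffices to show that both partition functions are at least $(1-CN^d/\Lambda)Z_N^\flat$. For $W$, use (2.2) and the bound on $W-V^\flat$. For $V$, note that $V=V^\flat$ wherever $|(V^\flat)'|<\Lambda$, and use (2.2) and Markov's inequality. ∎

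**From now on the potential is $W$**, except in Lemma 12. We write $\sigma_N^W$ for its finite-volume surface tension. By Lemma 1 and (F1), it suffices to prove (B) and (C) for this model.

The event
$$\Omega=\{\max_e|z_e|\le\min(b+1/N,\log^2N)\}$$
holds w.o.p. The bound $\log^2N$ follows from (2.2) and (F1). If some $|z_e|>b+1/N$, then $H\ge\Lambda/N$, whereas $\mathbb Ee^{H/2}\le e^{CN^d}$.

**Lemma 2.** *For every $\varepsilon>0$ there is $a<b$ such that, for all large $N$ and all edge sets $F$,*
$$\mathbb P(\Omega\text{ and }|z_e|>a\text{ for all }e\in F)\le\varepsilon^{|F|}.$$

*Proof.* Passing to a subset of size at least $|F|/4d$, we may assume that $F$ consists of $k$ vertex-disjoint edges.

*Case $b<\infty$.* Let $f$ be the density of $(z_e)_{e\in F}$. It is log-concave. Moving the height at the head $x$ of $e$ changes only the coordinate $z_e$, so $\int|\partial_ef|\le\mathbb E|\partial_xH|\le C$.

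Integrate the tangent inequality for $\log f$ against $f$. This gives $\log\max f\le k+\int f\log f$. Next, $\int f\log f$ is at most the sum over $e$ of the expected logarithm of the conditional density of $z_e$ given the other coordinates. A one-dimensional density is bounded by its total variation. Jensen's inequality therefore gives
$$\int f\log f\le\sum_e\log\int|\partial_ef|\le Ck .$$
Thus $f\le C^k$, and the probability in question is at most $(C(b-a+1/N))^k$.

*Case $b=\infty$.* Let $j_e=\pm\kappa$ on $F$ and $j_e=0$ elsewhere. Let $\varphi'$ have Hamiltonian $H'=H-(j,\nabla\varphi)$. Let $S$ be the set of heads of $F$, and pin both fields at one of the tails.

We couple $\varphi$ and $\varphi'$ in two steps. First integrate out the variables in $S$, run the Langevin dynamics of the two marginals with the same Brownian motions as in [FS], and take the stationary coupling. Then sample $\varphi_S$ and $\varphi'_S$ independently from their conditional laws.

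Consider $\mathbb E[(\partial_xH'(\varphi')-\partial_xH(\varphi))(\varphi'_x-\varphi_x)]$. Its sum over $x\notin S$ vanishes by stationarity. For $x\in S$ it equals $2$, by integration by parts and conditional independence. Hence
$$\sum_e\mathbb E\big[(W'(z'_e)-W'(z_e))(z'_e-z_e)\big]=2k+\sum_{e\in F}j_e\,\mathbb E[z'_e-z_e].\tag{2.3}$$
Every term on the left is nonnegative.

Fix $e\in F$ with head $x$. Let $A$ be the event that, for some value of $\varphi_x$, all edges at $x$ have $|z|\le M$. By (2.2), (F1) and Cauchy–Schwarz, we can fix $M$ so that $\mathbb E[|z_e'|1_{A^c}]\le\frac12\mathbb E|z_e'|$.

On $A$, given $\varphi'$ and the other coordinates of $\varphi$, each sign of $z_e$ has probability at least $c$. Also $W'(z)\ge c$ for $z\ge C$. So the term of $e$ on the left of (2.3) is at least $c\,\mathbb E|z'_e|-C$.

For a small fixed $\kappa$ we obtain $\sum_F\mathbb E|z'_e|\le Ck$. By convexity,
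$$\log\mathbb Ee^{(j,\nabla\varphi)}\le\mathbb E(j,\nabla\varphi')\le Ck.$$
Summing over the signs bounds the probability in question by $C^ke^{-\kappa ak}$. ∎

## 3. Adding noise

Put $\ell=e^{2\sqrt{\log N}}$. It exceeds every power of $\log N$, and $\ell\prec1$. Let $s\in\{1,\ell^{-1/2}\}$ and
$$\psi=\varphi+s^{-1/2}\zeta,$$
where the $\zeta_x$ are independent standard Gaussians. We regard $(\varphi,\psi)$ modulo a common additive constant.

Let $\langle\cdot\rangle$ denote conditional expectation given $\psi$. It corresponds to the density proportional to $\exp(-H(\varphi)-\frac s2|\varphi-\psi|^2)$ on $\mathbb R^{\mathbb T}$. For a function $A$ on edges define
$$\mathcal F(A)=-\log\int_{\mathbb R^{\mathbb T}}\exp\Big(-\sum_eW(A_e+\nabla\eta(e))-\frac s2|\eta|^2\Big)d\eta,\qquad\tau_e=\frac{\partial\mathcal F}{\partial A_e}.$$
The field $\psi$ has Hamiltonian $\mathcal H(\psi)=\mathcal F(\xi+\nabla\psi)$. We always evaluate $\tau$ and its derivatives at $\xi+\nabla\psi$. Then $\tau_e=\langle W'(z_e)\rangle$, so
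$$\partial\sigma_N^W/\partial\xi_i=\mathbb E\tau_e\quad\text{for $e$ in direction }i.\tag{3.1}$$
The Hessian of $\mathcal H$ is
$$L=\nabla^*D\tau\,\nabla=s(I-K),\qquad K_{xy}=s\operatorname{Cov}(\varphi_x,\varphi_y\mid\psi).$$
The derivatives of $\tau$ are sums of conditional cumulants of the variables $W^{(j)}(z_e)$. So (F2) gives the deterministic bounds
$$\|D^k\tau\|\le N^{C_k}\quad(k\ge1),\qquad L\ge N^{-C}\Pi.\tag{3.2}$$

We recall the Helffer–Sjöstrand representation [NS] for $\langle\cdot\rangle$. Let $\mathcal L$ be the Langevin generator of this measure. On functions $u_x(\varphi)$ let $\mathcal A=-\mathcal L+\nabla^*W''(z)\nabla$. Its quadratic form is $\mathcal Q(u)=\sum_x\langle\Gamma_x(u)\rangle$, where
$$\Gamma_x(u)=\sum_y(\partial_yu_x)^2+\tfrac12\sum_{e\ni x}W''(z_e)\nabla u(e)^2.$$
The operator $\mathsf T=s(s+\mathcal A)^{-1}$ is a symmetric Markov operator on $\mathbb T\times\mathbb R^{\mathbb T}$, and
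$$\operatorname{Cov}(f,g\mid\psi)=s^{-1}\sum_x\langle\partial_xf\,(\mathsf T\partial g)_x\rangle .$$
Thus $K_{xy}=\langle(\mathsf T\delta_y)_x\rangle$ is a symmetric stochastic matrix. Hölder's inequality gives, for $p\in\{4,\infty\}$ and with conditional norms,
$$|\operatorname{Cov}(f,g\mid\psi)|\le s^{-1}\sum_{x,y}K_{xy}^{1-2/p}\|\partial_xf\|_p\|\partial_yg\|_p.\tag{3.3}$$
So $L$ is the graph Laplacian with conductances $\mathsf c_{xy}=sK_{xy}$. We write
$$\gamma_x(v)=\sum_y\mathsf c_{xy}(v_x-v_y)^2,\qquad\mathcal E(v)=(v,Lv)=\tfrac12\sum_x\gamma_x(v),\qquad m_x=\sum_y\mathsf c_{xy}|x-y|^2.$$

## 4. Upper bounds

Take $a<b$ from Lemma 2 with $\varepsilon$ small depending on $d$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[-a,a]$ and compactly supported in $(-b,b)$. Put $\chi_x=\prod_{e\ni x}\chi(z_e)$.

Give each edge with tail $x$ the length $\chi_x^2$, and let $\mathsf d$ be the resulting first-passage distance. It is Lipschitz in $\varphi$. Differentiating along a geodesic gives, almost everywhere,
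$$|\partial\,\mathsf d(o,x)|^2\le C\,\mathsf d(o,x).\tag{4.1}$$
A self-avoiding path with $n$ edges and length less than $n/2$ touches at least $n/8$ edges with $|z_e|>a$. Lemma 2 and a union bound give
$$\mathbb P\big(\Omega,\ \mathsf d(o,x)<|x-o|/2\big)\le Ce^{-|x-o|}.\tag{4.2}$$

**Lemma 3.** $\ \mathbb EK_{ox}\le Ce^{-c\sqrt{s|x-o|}}+\mathbb P(\Omega^c)$.

*Proof.* We first show that, for functions $w(\varphi)$,
$$\Big\langle\sum_{e\ni x}W''(z_e)\chi_x^2w^2\Big\rangle\le C\langle w^2+(\partial_xw)^2\rangle.\tag{4.3}$$
Put $f=\chi_xw$, $\alpha=\partial_xH$ and $\beta=s(\varphi_x-\psi_x)$. Integration by parts gives $\langle\partial_x((\alpha-\beta)f^2)\rangle=\langle(\alpha^2-\beta^2)f^2\rangle$. By Young's inequality,
$$\langle(\partial_x\alpha)f^2\rangle\le\langle(s+2\alpha^2)f^2+2(\partial_xf)^2\rangle.$$
Since $|\alpha|\le C$ where $\chi_x\neq0$, this proves (4.3).

Now use Agmon's method, with a weight that depends on $\varphi$. Let $u=\mathsf T\delta_o$, so that $0\le u\le1$, and let $\rho_x=\exp(\kappa\sqrt{1+\mathsf d(o,x)})$ with $\kappa\le1$. Testing $(s+\mathcal A)u=s\delta_o$ with $\rho^2u$ gives
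$$\mathcal Q(\rho u)+s\|\rho u\|^2=s\langle\rho_o^2u_o\rangle+\Big\langle\sum_x|\partial\rho_x|^2u_x^2+\sum_{e=(x,y)}W''(z_e)(\rho_x-\rho_y)^2u_xu_y\Big\rangle .$$
By (4.1), $|\partial\rho_x|\le C\kappa\rho_x$. Also $(\rho_x-\rho_y)^2\le C\kappa^2\chi_x^2\rho_x\rho_y$. By (4.3), the right side is at most $Cs+C\kappa^2(\|\rho u\|^2+\mathcal Q(\rho u))$.

For $\kappa=c\sqrt s$ we obtain $\|\rho u\|\le C$. Since $K_{ox}=\langle u_x\rangle$, the lemma follows from (4.2). ∎

For $s=1$, Lemma 3 and translation invariance give
$$\mathbb E\,\mathcal E(v)\le C\|\nabla v\|_2^2.\tag{4.4}$$
The left side is the Fisher information of $\psi$ in the direction $v$. It decreases when independent noise is added, so (4.4) also holds for $s=\ell^{-1/2}$. Taking $v=e^{2\pi ix_j/N}$ and summing over $j$ gives
$$\mathbb Em_x\le C.\tag{4.5}$$
Lemma 3 also shows that $K_{xy}$ is negligible when $|x-y|>\ell$.

Call an edge function *closed* if it has the form $\omega=q+\nabla v$ with $q$ a constant vector. Put
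$$|\omega|_e=\max_{\operatorname{dist}(e,e')\le\ell^2}|\omega(e')|+N^{-10d}\|\omega\|_\infty .$$

**Lemma 4.** *For each $k\ge1$ there is $\Xi\prec1$ such that, for all $e$ and all closed $\omega_1,\dots,\omega_k$,*
$$|D^k\tau_e[\omega_1,\dots,\omega_k]|\le\Xi\prod_j|\omega_j|_e.$$

*Proof.* We first show that $\langle|W'(z_e)|\rangle\prec1$. Let $o$ be the tail of $e$, and put $\eta_y=(1-\mathsf d(o,y))_+$ and $u_y=\eta_y(\varphi_y-\varphi_o)$. Integration by parts gives
$$\Big\langle\sum_{e'}W'(z_{e'})\nabla u(e')\Big\rangle=\sum_y\langle\partial_yu_y-s(\varphi_y-\psi_y)u_y\rangle .$$
For $e'=(x,y)$ we have $\nabla u=\eta_x\nabla\varphi+(\varphi_y-\varphi_o)\nabla\eta$. By (2.1), the first part contributes at least $c|W'(z_e)|-C\sum_x\eta_x$. In the second part $|W'\nabla\eta|\le C$, because $|\nabla\eta(e')|\le\chi_x^2$.

By (4.2), w.o.p. $\eta$ is supported within distance $\log^2N$ of $o$. Together with (4.1) and $\Omega$, this shows that all remaining terms are $\prec1$, as required.

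Next, a partial derivative of $\tau_e$ is negligible if it involves an edge at distance more than $\ell^2/3$ from $e$. Indeed, the edges involved then split into two groups at distance more than $2\ell$. Each cumulant that occurs is a combination of products of centered moments, with one factor a covariance between the two groups. Apply (3.3) with $p=4$.

We may therefore replace $\omega_j$ by $\nabla v_j$. Here $v_j$ is the primitive of $\omega_j$ on the ball of radius $\ell^2/2$ about $o$ with $v_j(o)=0$, extended by zero. Then $\|v_j\|_1\le\ell^C|\omega_j|_e$.

The quantity $D^k\tau_e[\nabla v_1,\dots,\nabla v_k]$ is $s^k$ times the joint conditional cumulant of $W'(z_e),(v_1,\varphi),\dots,(v_k,\varphi)$. By Gaussian concentration for $\langle\cdot\rangle$, we have $|\varphi_x-\langle\varphi_x\rangle|\le s^{-1/2}\log N$ outside a set of negligible conditional probability. The first step now gives the bound. ∎

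## 5. Lower bounds and localization

### Regular sites

Locally write $\phi_y=\varphi_y+\xi\cdot y$, so that $z=\nabla\phi$. We will choose constants $J\ge4$, $M$ and a new threshold $a<b$. Call a site $x$ *regular* if

1. $|z_e|\le a$ for all edges in the ball $\{|y-x|\le J\}$;
2. $|\phi_y-\phi_x|\le a(J-2)$ whenever $|y-x|=J$;
3. $|\zeta_y|\le M$ on that ball.

**Lemma 5.** *If $x$ is an endpoint of $e$, then for all $g(\varphi)$,*
$$\langle1_{x\text{ regular}}\,g^2\rangle\le C\langle|\partial g|^2+W''(z_e)g^2\rangle.$$

*Proof.* Define $\lambda>0$ by $W(\lambda)=W(0)+1$. Then $c\le\lambda\le C$ and
$$\int_{-\lambda}^\lambda W''=2W'(\lambda)\ge2/\lambda.$$
Fix $\delta>0$, independent of $N$, with $\delta\le\lambda/4$ and $a+2\delta<b$.

Condition on the heights outside $B=\{|y-x|<J\}$. We may assume that some configuration $\phi^*$ with these outside heights makes $x$ regular. Let $D\subset\mathbb R^B$ be the convex set on which $|z|\le\max(a+2\delta,\lambda)$ for all edges meeting $B$. Its diameter is bounded. The conditional density varies by a bounded factor on $D$, because $W\le C$ there and $\phi^*$ satisfies condition 3.

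Define $\phi^0$ by truncating $\phi^*_y-\phi^*_x$ at $\pm a(|y-x|-2)_+$ and adding back $\phi^*_x$. This function is $a$-Lipschitz and constant within distance $2$ of $x$. By condition 2, it agrees with $\phi^*$ at distance $J$.

Let $x'$ be the other endpoint of $e$. Let $D'$ be the set of configurations
$$\phi^0+\eta+\tfrac t2(\delta_{x'}-\delta_x),\qquad\eta\in[-\delta,\delta]^B,\quad\eta_x=\eta_{x'},\quad|t|\le\lambda.$$
Then $D'\subset D$, the volume of $D'$ is at least $c$, and $|z_e|=|t|$ on $D'$.

On each segment with $\eta$ fixed, $\min g^2\le C\int W''g^2\,dt$. Hence $\int g^2dt\le C\int(|\partial g|^2+W''g^2)dt$. Integrate this over $\eta$. The Poincaré inequality on the convex set $D$ gives $\int_Dg^2\le C\int_D|\partial g|^2+C\int_{D'}g^2$, which finishes the proof. ∎

### Holes

Partition $\mathbb T$ into a grid of boxes with sides in $[J,2J]$. Call a box, and all its sites, *bad* if it contains an irregular site. An edge is *good* if neither endpoint is bad. For any $\varepsilon>0$ we can choose $J,a,M$ so that
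$$\mathbb P(\Omega\text{ and }k\text{ given boxes are bad})\le\varepsilon^k.\tag{5.1}$$

To see this, take $a_0$ from Lemma 2 with $\varepsilon=1/16$, and fix $a_1\in(a_0,b)$. Suppose $a\ge a_1$ and $J\ge4a_1/(a_1-a_0)$. If condition 1 holds and condition 2 fails at $y$, then at least half the edges of a fixed geodesic from $x$ to $y$ have $|z_e|>a_0$.

Among $k$ bad boxes, at least $ck$ are at mutual distance more than $2J$ and are bad for the same reason. By Lemma 2, failure of condition 2 costs a factor $CJ^{2d}2^{-J}$ per box. Choose $J$ large to make this small. Then choose $a$ and $M$ to handle conditions 1 and 3. This proves (5.1).

Fix $\varepsilon$ small depending on $d$. By (5.1), w.o.p. every $*$-connected cluster of bad sites has at most $\log^2N$ sites. Let $\Omega'$ be the intersection of this event with $\Omega$.

On $\Omega'$, lift to $\mathbb Z^d$ and fill in the bounded components of the complement of each cluster. The maximal filled clusters are the *holes*. They are pairwise nonadjacent. By (F3), each hole has a *rim*: a set connected by good edges, lying outside all holes, which contains the hole's outer neighbors.

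Let $n_e$ be the size of the hole touched by $e$, and let $n_e=1$ if there is none. Counting connected sets of boxes in (5.1) gives
$$\mathbb E[n_e^21_{\Omega'}]\le C,\qquad\mathbb P(\Omega',\ x\text{ is in a hole})\le1/20.\tag{5.2}$$
Moreover, w.o.p.,
$$\sum_{e\subset Q}n_e^d\le C|Q|\quad\text{for all cubes $Q$ with side in }[\ell,N].\tag{5.3}$$
Indeed, the left side is at most $C|Q|+C\sum_{\mathcal C}|\mathcal C|^p$, where $p=d(d+1)$ and the sum is over clusters in $2Q$. Distinct clusters are disjoint. So for $\kappa=(\log N)^{-2p}$, (5.1) gives
$$\mathbb E\Big[1_{\Omega'}\exp\Big(\kappa\sum_{\mathcal C}|\mathcal C|^p\Big)\Big]\le\prod_{\mathcal C}\big(1+2\kappa|\mathcal C|^p\varepsilon^{\#\text{boxes of }\mathcal C}\big)\le e^{C\kappa|Q|},$$
where the product is over all possible clusters. Since $\kappa|Q|\gg\log N$, (5.3) follows.

For a function $u$, let $\tilde u$ equal $u$ outside the holes. On each hole, let $\tilde u$ equal the value of $u$ at a chosen site of its rim. Cauchy–Schwarz along the rims gives
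$$\sum_{e\subset Q}n_e^{-2}\,\nabla\tilde u(e)^2\le C\sum_{e\subset2Q\text{ good}}\nabla u(e)^2\tag{5.4}$$
for cubes of side at least $\ell$, and likewise on all of $\mathbb T$.

### A local energy inequality

Let $v:\mathbb T\to\mathbb R$ and $u=\mathsf Tv$. Put $w=\mathsf T(v^2)-u^2$ and
$$\mathsf e_x=s(u_x-v_x)^2+2\Gamma_x(u).$$
Since $\mathcal A(u^2)=2u\mathcal Au-2\Gamma(u)$ and $\mathcal Au=s(v-u)$, we have $(s+\mathcal A)w=\mathsf e$. Also $w_x$ is a variance, so $s\langle w_x\rangle\le\gamma_x(v)$. By symmetry of $\mathsf T$, for every $S\subset\mathbb T$,
$$\sum_x\langle(\mathsf T1_S)_x\,\mathsf e_x\rangle\le\sum_{x\in S}\gamma_x(v).\tag{5.5}$$

### Proof of (C)

Take $s=1$. Let $\iota$ be the unit electrical current from $x$ to $y$ in $\mathbb T$ with unit conductances, and let $\mathcal R=\sum_e\iota_e^2$. The resistance $\mathcal R$ has the order stated in (C).

Let $\mathcal G\subset\Omega'$ be the event that $x,y$ lie outside the holes and $\sum\iota_e^2n_e^2\le C\mathcal R$. By (5.2), $\mathbb P(\mathcal G)\ge3/4$ for large $C$. On $\mathcal G$ we have $u_y-u_x=(\iota,\nabla\tilde u)$, so (5.4) gives
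$$(v_x-v_y)^2\le C\mathcal R\Big(\|u-v\|_2^2+\sum_{e\text{ good}}\nabla u(e)^2\Big).$$
Lemma 5 and (5.5) with $S=\mathbb T$ yield $(v_x-v_y)^2\langle1_{\mathcal G}\rangle\le C\mathcal R\,\mathcal E(v)$.

We finish with the quantile argument of [MP]. Let $X=\psi_x-\psi_y$ have density $e^{-w}$, with maximum $h$. By (F2),
$$w''(X)\ge c\,\mathbb P(\mathcal G\mid X)/\mathcal R.$$
Since $\mathbb E|w'(X)|=2h$, the event $|w'(X)|\le8h$ has probability at least $3/4$. Hence
$$c/\mathcal R\le\mathbb E[w''(X)1_{|w'(X)|\le8h}]\le16h^2.$$
By (F1), $\operatorname{Var}X\le C\mathcal R$.

Conversely, (4.4) and the Cramér–Rao inequality give $\operatorname{Var}X\ge c\mathcal R$. Now $\operatorname{Var}(\varphi_x-\varphi_y)=\operatorname{Var}X-2$. This variance is also at least $c$, because the density of $\varphi_x-\varphi_y$ is at most $\mathbb E|\partial_xH|\le C$. Together these prove (C). ∎

### Ellipticity at large scales

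**From now on $s=\ell^{-1/2}$.** We write $v_Q$ for the mean of $v$ on $Q$.

**Lemma 6.** *There is $C_0$ such that, w.o.p., every cube $Q$ with side $r\in[\ell^{C_0},N]$ satisfies*
$$\sum_{x\in Q}(v_x-v_Q)^2\le C_0r^2\sum_{x\in3Q}\gamma_x(v)\quad\text{for all }v.\tag{5.6}$$
*For each $\varepsilon>0$, w.o.p. every cube with side in $[N^\varepsilon,N]$ satisfies*
$$\sum_{x\in Q}m_x\le C_0|Q|.\tag{5.7}$$

*Proof. Step 1: small sets are not traps.* We claim that w.o.p. the following holds for every set $D$ of diameter at most $\log^3N$ and every $x\in D$. There is a site $y$ in the outer boundary $\partial D$ with
$$K_{xy}\ge\ell^{-d-1}.\tag{5.8}$$
We may assume that $\langle z_e^2\rangle\le\log^5N$ for all $e$.

Suppose first that $\sum_{x'\in D}K_{xx'}\ge\frac12$. Then $K_{xx'}\ge1/(2|D|)$ for some $x'\in D$. Since $\operatorname{Var}(\varphi_x\mid\psi)\le1/s$, Cauchy–Schwarz gives $|K_{xy}-K_{xx'}|\le\sqrt s\,(\log N)^C$ for all $y\in\partial D$. This proves (5.8).

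Otherwise Lemma 3 gives $x'\notin D$ with $K_{xx'}\ge c\ell^{-d}$. The conditional mean of $\varphi_{x'}$ given $\psi$ and $\varphi_{D\cup\partial D}$ depends on $\varphi$ only through $\varphi_{\partial D}$. Its partial derivatives lie in $[0,1]$, by the comparison principle for the Langevin dynamics. So (3.3) gives the Simon–Lieb type inequality $K_{xx'}\le\sum_{y\in\partial D}K_{xy}$. Again (5.8) follows.

*Step 2: proof of (5.6).* Let $u=\mathsf Tv$ and
$$G(\varphi)=\sum_{x\in2Q}s(u_x-v_x)^2+\sum_{e\subset2Q\text{ good}}\nabla u(e)^2 .$$
We have the pointwise bound $\mathsf e_x\le N^C(\operatorname{osc}v)^2$. This follows from the equation $(s-\mathcal L)u=sv-\nabla^*W''\nabla u$ and the standard estimate $\|\partial e^{t\mathcal L}f\|_\infty\le t^{-1/2}\|f\|_\infty$ for log-concave measures.

For $x\in2Q$, the quantity $\langle1-(\mathsf T1_{3Q})_x\rangle=\sum_{y\notin3Q}K_{xy}$ is negligible. So (5.5) and Lemma 5 give, w.o.p.,
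$$\langle G\rangle\le C\sum_{3Q}\gamma_x(v)+N^{-3}(\operatorname{osc}v)^2.$$

W.o.p., $\Omega'$ and (5.3) have joint conditional probability at least $\frac12$. Choose a $\varphi$ satisfying them with $G(\varphi)\le2\langle G\rangle$. Apply the Sobolev–Poincaré inequality with exponent $q=2d/(d+2)$, then Hölder's inequality, (5.3) and (5.4):
$$\sum_Q(\tilde u-\tilde u_Q)^2\le C\Big(\sum_{e\subset Q}|\nabla\tilde u|^q\Big)^{2/q}\le C\Big(\sum_{e\subset Q}n_e^d\Big)^{2/d}\sum_{e\subset Q}\frac{|\nabla\tilde u|^2}{n_e^2}\le Cr^2G.$$
Also
$$\sum_Q(v-\tilde u)^2\le\ell^C\Big(G+\sum_{3Q}\gamma_x(v)\Big).$$
Outside the holes this is immediate. For $x$ in a hole, pass from $v_x$ to $v_y$ on the rim by (5.8), then to $u_y$, and then along the rim.

This proves (5.6) up to an error $CN^{-1}(\operatorname{osc}v)^2$. To remove it, first truncate $v$ to its range on $Q$. This preserves the left side, decreases each $\gamma_x(v)$, and makes $(\operatorname{osc}v)^2$ at most twice the left side. So the error can be absorbed.

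The same truncation shows that (5.6) survives, with constant $2C_0$, any change of the conductances by at most $N^{-10d}$. Note also that (5.6) and (3.2) imply
$$\|\nabla v\|_2^2\le\Xi\,\mathcal E(v).\tag{5.9}$$

*Step 3: proof of (5.7).* Let $F=|Q|^{-1}\sum_Qm_x$. For $x\ne y$ we have $D\mathsf c_{xy}[v]=-(\nabla\delta_x,D^2\tau[\nabla\delta_y,\nabla v])$. Lemma 4 and (5.9) give
$$|DF[v]|\le\Xi|Q|^{-1/2}\mathcal E(v)^{1/2}.$$
By (F2), $F-\mathbb EF\prec|Q|^{-1/2}$. Now use (4.5). ∎

## 6. A deterministic Hölder estimate

We adapt Nash's argument [N]. For time-dependent symmetric conductances, let $P_{t,t'}$, $t\ge t'$, be the propagator of $\partial_tp=-L_tp$. It is doubly stochastic, and its adjoint is the propagator for the time-reversed conductances. The norm $\|\cdot\|_\infty$ of an operator is its $\ell^\infty\to\ell^\infty$ norm.

If a probability vector $p_t$ solves the equation, its entropy $S=-\sum p\log p$ satisfies $S'=(Lp,\log p)\ge4\mathcal E(\sqrt p)$. Hence, with no further assumptions,
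$$\int\mathcal E(\sqrt{p_t})\,dt\le d\log N.\tag{6.1}$$

**Proposition 7.** *Let $\log N\le r_0\le N^{1/10}$. Suppose that at all times $\sum_y\mathsf c_{xy}\le1$, that $\mathsf c_{xy}=0$ for $|x-y|>r_0$, and that (5.6) and (5.7) hold for all cubes with side in $[r_0,N]$. Then there are $C,\theta_0>0$, depending only on $d$ and $C_0$, such that with $\bar t=1+\min(t,N^2)$,*
$$\|P_{t,0}\Pi\|_{2\to2}\le e^{-t/CN^2},\qquad P_{t,0}(x,y)\le r_0^C\,\bar t^{\,-d/2},\qquad\|\nabla P_{t,0}\|_\infty\le r_0^C\,\bar t^{\,-\theta_0/2}.$$

*Proof.* The first bound follows from (5.6) with $r=N$. Let $p_t$ be the solution with $p_0=\delta_x$.

*Step 1: upper bound.* Covering $\mathbb T$ by cubes gives
$$\|f\|_2^2\le Cr^2\mathcal E(f)+Cr^{-d}\|f\|_1^2\qquad(r_0\le r\le N).$$
So $Y=\|p_t\|_2^2$ satisfies $Y'\le-cr^{-2}(Y-Cr^{-d})$. It falls below $2Cr_0^{-d}$ within time $Cr_0^2\log r_0$, and each further doubling of $r$ takes time $Cr^2$. By duality,
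$$\|p_t\|_\infty\le Ct^{-d/2}\quad\text{for }t_0:=2r_0^3\le t\le N^2.\tag{6.2}$$
This gives the second bound.

*Step 2: displacement.* Let $M=\sum_y|y-x|p_t(y)$. Cauchy–Schwarz gives $M'\le C\mathcal E(\sqrt p)^{1/2}(m,p)^{1/2}$. Apply (5.6) to $\sqrt p$ on cubes of side $r_0$, and use (5.7) and $m_y\le r_0^2$. This gives $(m,p)\le C+Cr_0^4\mathcal E(\sqrt p)$. Thus $M'\le C\sqrt{S'}+Cr_0^2S'$. Since $S\le dr_0$,
$$M(t)\le Cr_0^3+C\int_{t_0}^t\sqrt{S'}.$$

By (6.2), $U=S-\frac d2\log t+C$ is nonnegative on $[t_0,N^2]$. Also $\sqrt{S'}\le\sqrt{d/2t}+U'\sqrt{t/2d}$. Integrating by parts gives $1+M\le C\sqrt t\,(1+U)$ for $t\ge r_0^6$.

On the other hand, every probability vector satisfies $S\le d\log(1+M)+C$. So $1+M\ge c\sqrt t\,e^{U/d}$. Therefore $U\le C$, and
$$M(t)\le C\sqrt t\quad\text{for }r_0^6\le t\le N^2.\tag{6.3}$$

*Step 3: overlap.* Let $A\ge1$ and $r_0^4\le R\le N/10$. Suppose $p,p'$ start from two points within distance $AR$ of a site $o$. We claim that
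$$\sum_y\min(p_{R^2}(y),p'_{R^2}(y))\ge c_A>0.\tag{6.4}$$

Let $\rho$ be the probability vector proportional to $e^{-|y-o|/R}$. Then
$$\operatorname{Var}_\rho f\le CR^2\sum_{y,y'}\mathsf c_{yy'}\sqrt{\rho_y\rho_{y'}}(f_y-f_{y'})^2.$$
To see this, divide $\mathbb T$ into boxes with sides in $[R,2R]$. Inequality (5.6) controls the variance within each box and the differences of adjacent box means. The box weights are comparable to a product of two-sided geometric laws, which has a bounded Poincaré constant.

Let $G=\sum\rho\log(R^dp)$ and $f=\log(p/\sqrt\rho)$. A direct computation gives
$$G'=\sum_{y,y'}\mathsf c_{yy'}\sqrt{\rho_y\rho_{y'}}\,\big(\cosh(f_y-f_{y'})-1\big)-\mathcal E(\sqrt\rho).$$
By (5.7), $\mathcal E(\sqrt\rho)\le CR^{-2}$. Also $\operatorname{Var}_\rho\log\rho\le C$. Hence
$$R^2G'\ge c\operatorname{Var}_\rho(\log p)-C.$$

For $t\in[R^2/2,R^2]$, (6.2) and (6.3) show that $R^dp\le C$ everywhere and that $R^dp\ge c$ on a set of $\rho$-measure at least $c_A$. Thus $R^2G'\ge c_AG^2-C_A$, which forces $G(R^2)\ge-C_A$.

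By Markov's inequality, $R^dp_{R^2}\ge c_A$ on a set of $\rho$-measure at least $3/4$. The same holds for $p'$. Since $\rho\le CR^{-d}$, (6.4) follows.

*Step 4: iteration.* By time reversal, (6.3) and (6.4) apply to the rows of any propagator $P$ over a time interval of length $R^2$. Let $(Y,Y')$ be a maximal coupling of the rows $y$ and $y'$. Put $u=|y-y'|/R$. Then $\mathbb E|Y-Y'|/R\le u+C_1$.

Take $A=2C_1$ and $\kappa=c_A/(2A+2C_1)$. Then
$$\mathbb E\big[1_{Y\ne Y'}+\kappa|Y-Y'|/R\big]\le\begin{cases}1-c_A/2,&u\le A,\\ 1+\frac32\kappa u,&u>A.\end{cases}$$
In both cases this is at most $q(1+2\kappa u)$, for a constant $q<1$. So the seminorms
$$[f]_R=\max_{y,y'}\frac{|f_y-f_{y'}|}{1+\kappa|y-y'|/R}$$
satisfy $[Pf]_{R/2}\le q[f]_R$. Iterate from $R=c\sqrt{\bar t}$ down to $r_0^4$. This proves the third bound. ∎

## 7. The Lipschitz estimate

Let $\psi_t$, $t\in\mathbb R$, be the stationary mean-zero solution of
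$$d\psi_t=-\nabla^*\tau(\xi+\nabla\psi_t)\,dt+\sqrt2\,\Pi\,dB_t.\tag{7.1}$$
It is reversible. By (3.2), it depends smoothly on $\xi$ and on Cameron–Martin shifts of $B$, with derivatives bounded by powers of $N$. Let $P_{t,t'}$ be the propagator of $L_t=L(\psi_t)$. Put $\bar P_t=\mathbb EP_{t,0}$ and $T_*=N^2\log^2N$.

Lemmas 4 and 6, and the negligibility of long conductances, hold simultaneously at all times in $[-T_*,T_*]$. To see this, take a union bound over a fine polynomial time grid, and use (3.2) and the Hölder continuity of the paths. In the same way, the estimates below are uniform in their time arguments.

Deleting the conductances of range greater than $\ell$ changes $P$ negligibly. So for every small $\varepsilon>0$, Proposition 7 applies w.o.p. with $r_0=N^\varepsilon$, and its constants do not depend on $\varepsilon$. Therefore
$$P_{t,0}(x,y)\prec(1+t)^{-d/2}\quad(t\le T_*),\qquad P_{T_*,0}\Pi\text{ is negligible}.\tag{7.2}$$
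By (3.2), time lags beyond $T_*$ contribute negligibly to all integrals below. Proposition 7 also gives the following statement for $\theta=\theta_0$:
$$\|\nabla P_{t,0}\|_\infty\prec(1+t)^{-\theta/2}\quad(t\le T_*).\tag{$H_\theta$}$$
By reversibility, $(H_\theta)$ implies the same bound for the adjoint of $P$.

Let $\pi_t$ be either $P_{T,t}(x,\cdot)$ or $P_{t,0}(\cdot,y)$, for $0\le t\le T\le T_*$. By (6.1), (5.9) and Cauchy–Schwarz,
$$\int_0^T\|\nabla\pi_t\|_1^2\,dt\le C\int_0^T\|\nabla\sqrt{\pi_t}\|_2^2\,dt\prec1.\tag{7.3}$$
For edge functions $F_t$, put $I=\int_0^TP_{T,t}\nabla^*F_t\,dt$. Then (7.3) gives
$$\|I\|_\infty\le\Xi\sqrt T\,\sup_t\|F_t\|_\infty.\tag{7.4}$$
If $(H_\theta)$ holds with $\theta\le1$, then also
$$\|\nabla I\|_\infty\le\Xi\,(1+T)^{(1-\theta)/2}\sup_t\|F_t\|_\infty.\tag{7.5}$$
Indeed, for dyadic $\rho\ge1$, the part of $I$ with $T-t\in[\rho,2\rho]$ is $P_{T,T-\rho}$ applied to a function controlled by (7.4). The part with $T-t\le1$ is bounded trivially.

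For $h\in L^2(\mathbb R;\mathbb R^{\mathbb T})$, let $D_h$ be the derivative under the shift $dB\mapsto dB+\epsilon h\,dt$. We use the Gaussian moment inequality
$$\|X-\mathbb EX\|_p\le C_p\Big\|\sup_{\|h\|\le1}|D_hX|\Big\|_p.\tag{7.6}$$
The function $w_t=D_h\psi_t$ solves $\partial_tw=-L_tw+\sqrt2\,\Pi h$.

**Lemma 8.** $\displaystyle\ \sup_{\|h\|\le1}\int_0^T\sum_e|\nabla\pi_t(e)|\,|\nabla w_t|_e\,dt\prec1.$

*Proof.* Since $d\ge2$, (7.2) gives $\int_0^T\|\pi_t\|_2^2dt\prec1$. Duhamel's formula and Cauchy–Schwarz give $\sup_t\|w_t\|_\infty\prec1$ in the same way.

We have $\partial_t(w^2)=-L(w^2)-\gamma(w)+2\sqrt2\,w\,\Pi h$ and $\partial_t\pi=\pm L\pi$. Hence
$$\frac d{dt}(\pi,w^2)\le-(\pi,\gamma(w))+2|(L\pi,w^2)|+C\|w\|_\infty\|\pi\|_2\|h\|_2 .$$
Moreover,
$$|(L\pi,w^2)|\le C\|w\|_\infty\mathcal E(\sqrt\pi)^{1/2}(\pi,\gamma(w))^{1/2}.$$
With (6.1), this gives $\int_0^T(\pi,\gamma(w))\,dt\prec1$.

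By (5.6), w.o.p. $|\nabla w|_e^2$ is at most $\ell^C\sum\gamma_y(w)+CN^{-20d}\|w\|_\infty^2$, where the sum is over $y$ within distance $\ell^C$ of $e$. For an endpoint $x$ of $e$, use $\pi_x\le2\pi_y+2(\sqrt{\pi_x}-\sqrt{\pi_y})^2$ and $\gamma_y(w)\le4\|w\|_\infty^2$. This gives
$$\sum_{e=(x,x')}(\pi_x+\pi_{x'})|\nabla w|_e^2\le\Xi\big((\pi,\gamma(w))+\|\nabla\sqrt\pi\|_2^2+N^{-20d}\big).$$
The time integral of the right side is $\prec1$. Since $|\nabla\pi(e)|=|\nabla\sqrt\pi(e)|(\sqrt{\pi_x}+\sqrt{\pi_{x'}})$, Cauchy–Schwarz and (7.3) finish the proof. ∎

**Lemma 9.** *If $(H_\theta)$ holds with $0<\theta\le1$, and $\beta=\theta/(d+1)$, then*
$$\|P_{T,0}-\bar P_T\|_\infty\prec(1+T)^{-\beta/2}\quad(T\le T_*).$$
*The same holds for the adjoint.*

*Proof.* Put $R=\sqrt{1+T}$, $p_t=P_{T,t}(x,\cdot)$ and $q_t=P_{t,0}(\cdot,y)$. Then
$$D_hP_{T,0}(x,y)=-\int_0^T\big(\nabla p_t,\,D^2\tau[\nabla q_t,\nabla w_t]\big)\,dt .$$
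The integrand is symmetric in $p$ and $q$, because $D^2\tau=D^3\mathcal F$.

By (7.2) and $(H_\theta)$, we have $\|\nabla q_t\|_\infty\prec R^{-d-\theta}$ for $t\ge T/2$, and $\|\nabla p_t\|_\infty\prec R^{-d-\theta}$ for $t\le T/2$. Lemma 4, Lemma 8 and (7.6) give
$$P_{T,0}(x,y)-\bar P_T(x,y)\prec R^{-d-\theta}.$$

Next, for any $f$,
$$P_{T,0}f-f=-\int_0^TP_{T,t}\nabla^*D\tau[\nabla f]\,dt.\tag{7.7}$$
Take $f=|\cdot-x|$ and use Lemma 4 and (7.4). This gives $\sum_yP_{T,0}(x,y)|y-x|\prec R$.

Now split the sum over $y$ at $|y-x|=R^{1+\beta}$. The two parts are $\prec R^{d\beta-\theta}$ and $\prec R^{-\beta}$, and $d\beta-\theta=-\beta$. The adjoint bound follows from reversibility. ∎

**Proposition 10.** *$(H_1)$ holds.*

*Proof.* Assume $(H_\theta)$ with $0<\theta<1$, and let $\beta=\theta/(d+1)$. Let $T=R^2\in[1,T_*]$ and $r=R^{1-\beta}/2$.

The operator $\bar P_t$ is a convolution. So, as in Delmotte–Deuschel [DD], its gradient can be moved to the other variable:
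$$\|\nabla\bar P_t\|_\infty\le\mathbb E\|\nabla P_{T,T-t}(0,\cdot)\|_1.$$
By (7.3), there is a deterministic $t\in[T/4,T/2]$ with $\|\nabla\bar P_t\|_\infty\prec1/R$.

Apply Lemma 9 on the interval $[T-r^2-t,\,T-r^2]$. Uniformly over $\|f\|_\infty\le1$, it gives
$$P_{T-r^2,0}f=f_1+f_2,\qquad\|\nabla f_1\|_\infty\prec R^{-1},\qquad\|f_2\|_\infty\prec R^{-\beta}.$$
Now propagate for the remaining time $r^2$. Use (7.7) and (7.5) for $f_1$, and $(H_\theta)$ for $f_2$:
$$\|\nabla P_{T,0}\|_\infty\prec r^{1-\theta}R^{-1}+r^{-\theta}R^{-\beta}\le CR^{-\theta'},\qquad1-\theta'=(1-\theta)(1-\beta).$$
Thus $(H_\theta)$ implies $(H_{\theta'})$. Starting from $\theta_0$, the exponents tend to $1$. So $(H_\theta)$ holds for every $\theta<1$. Since $T_*\le N^3$, this is equivalent to $(H_1)$. ∎

## 8. Smoothness of the surface tension

Fix a unit vector $q\in\mathbb R^d$. Let a superscript $(j)$ denote the $j$-th derivative in $\xi$ in the direction $q$, and put $\omega_t=\xi+\nabla\psi_t$. Each $\omega_t^{(j)}$ is closed.

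**Lemma 11.** *For every $j\ge1$ we have $\|\omega_t^{(j)}\|_\infty\prec1$. Also $\|\psi_t^{(1)}\|_\infty\prec1$.*

*Proof.* Differentiating (7.1) gives
$$\partial_t\psi^{(j)}=-L_t\psi^{(j)}-\nabla^*F_j.$$
Here $F_1=D\tau[q]$. For $j\ge2$, $F_j$ is a finite sum of terms $D^m\tau[\omega^{(j_1)},\dots,\omega^{(j_m)}]$ with all $j_i<j$.

By Lemma 4 and induction, $\|F_j\|_\infty\prec1$. Apply Duhamel's formula over a time interval of length $T_*$. The initial term is negligible by (7.2). So (7.5) with $\theta=1$ gives $\|\nabla\psi^{(j)}\|_\infty\prec1$.

For the last claim, differentiate the equation for $\psi^{(1)}$ with respect to the noise. Up to a negligible error,
$$D_h\psi^{(1)}_{T_*}(x)=-\int_0^{T_*}\big(\nabla P_{T_*,t}(x,\cdot),\,D^2\tau[\omega_t^{(1)},\nabla w_t]\big)\,dt.$$
This is $\prec1$ by Lemmas 4 and 8. Translation invariance gives $\mathbb E\psi^{(1)}=0$, so (7.6) concludes the proof. ∎

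Differentiate (3.1) and apply Lemmas 4 and 11. This gives
$$|D^j\sigma_N^W|\le C_{j,\varepsilon}N^\varepsilon\qquad(j\ge2,\ \varepsilon>0).\tag{8.1}$$

**Lemma 12.** *For the original potential $V$ and $N\le N'\le2N$, we have $|\sigma_N-\sigma_{N'}|\le CN^{-1/5}$.*

*Proof.* Let $H_B$ be the Hamiltonian of a box $B$ of side $N$, using internal edges only. Let $Y$ be the integral of $e^{-H_B}$ over $\{\|\varphi\|_\infty\le N^{1/4}\}$. Let $Y^0$ be the same integral with the extra constraint $|\varphi|\le N^{-1/2}$ on the inner boundary $\partial B$.

Put $\eta_x=\min\{1-N^{-1/4},\,N^{-3/4}(1+\operatorname{dist}(x,\partial B))\}$. For $e=(x,y)$ in direction $i$,
$$\xi_i+\nabla(\eta\varphi)(e)=\eta_xz_e+(1-\eta_x)\Big(\xi_i+\frac{\varphi_y\nabla\eta(e)}{1-\eta_x}\Big).$$
The last fraction has absolute value at most $N^{-1/4}$. By convexity,
$$H_B(\eta\varphi)\le H_B(\varphi)+C\sum_x(1-\eta_x).$$
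The map $\varphi\mapsto\eta\varphi$ has Jacobian $\prod\eta_x$, and $\sum\log(1/\eta_x)\le CN^{d-1/5}$. Therefore $Y^0\ge Ye^{-CN^{d-1/5}}$.

Now tile the torus of side $mN$, $m\le2N$, by copies of $B$. By (C) and (F1), the field pinned at $0$ satisfies $\|\varphi\|_\infty\le N^{1/4}-1$ with probability at least $\frac12$. Dropping the edges between boxes gives $Z_{mN}\le2Y^{m^d}$. Restricting every box to the domain of $Y^0$ gives
$$2N^{1/4}Z_{mN}\ge(Y^0e^{-CN^{d-1}})^{m^d}.$$
Hence $|\sigma_{mN}+N^{-d}\log Y|\le CN^{-1/5}$ for $1\le m\le2N$. So $\sigma_N$ is within $CN^{-1/5}$ of $\sigma_{NN'}$. The same argument applies to $\sigma_{N'}$. ∎

By Lemmas 1 and 12, the difference $\sigma^W_N-\sigma^W_{N'}$, each term with its own regularization, is $O(N^{-1/5})$ locally uniformly. Interpolate this with (8.1), using derivatives of sufficiently high order. The difference is then $O(N^{-1/6})$ in $C^j_{\rm loc}$ for every $j$. Summing over dyadic scales gives
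$$\sigma\in C^\infty((-b,b)^d),\qquad\sigma_N^W\to\sigma\ \text{ in }C^\infty_{\rm loc}.\tag{8.2}$$
This proves (A) except for the positivity of $D^2\sigma$, which is proved next.

## 9. The scaling limit

By the Helffer–Sjöstrand formula for (7.1), the covariance matrix of $\psi_t$ is $\int_0^\infty\bar P_t\Pi\,dt$. Let $\hat C(k)$ be its eigenvalue on $e^{ik\cdot x}$, where $k=2\pi n/N\in[-\pi,\pi]^d$ and $n\neq0$.

**An upper bound.** Choose a lattice vector $y$ with $|y|\le C/|k|$ and $|1-e^{ik\cdot y}|\ge1$. By (5.6), w.o.p., for all $v$,
$$|(e^{ik\cdot x},v)|^2\le N^d\|v(\cdot+y)-v\|_2^2\le CN^d(|k|^{-2}+\ell^C)\,\mathcal E(v).$$
So (F2) and (3.2) give
$$\hat C(k)\le C(|k|^{-2}+\ell^C).\tag{9.1}$$

**Identification of the covariance.** Fix $n$. Let $\Phi_t$ be the derivative of $\psi_t$ in $\xi$ along the vector $k$, and let $j_t=D\tau[k+\nabla\Phi_t]$. By Lemmas 4 and 11 and by (3.1),
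$$\|\Phi\|_\infty+\|j\|_\infty\prec N^{-1},\qquad\partial_t\Phi=-\nabla^*j,\qquad\mathbb Ej=D^2\sigma_N^W\,k.$$

Put $v_x=e^{ik\cdot x}$ and $u=v(1+i\Phi)$. On edges within distance $2\ell^2$ of $x$, the closed function $\nabla u-iv_x(k+\nabla\Phi)$ is $\prec N^{-2}$. So for $e$ with tail $x$, Lemma 4 gives
$$D\tau_e[\nabla u]=iv_xj(e)+r(e),\qquad r\prec N^{-2}.$$
Consequently
$$(\partial_t+L_t)u=v\,\kappa_t+\nabla^*r+r',\qquad\kappa_t(x)=\sum_lk_l\,j_t(x-\mathbf e_l,x),$$
with $r'\prec N^{-3}$. Here $\kappa\prec N^{-2}$ and $\mathbb E\kappa=k\cdot D^2\sigma_N^Wk$.

Apply Duhamel's formula on $[0,T_*]$. The initial term is $\prec N^{-1}$, by (7.2) and because $v$ has mean zero. The terms with $r$ and $r'$ are also $\prec N^{-1}$, using (7.4) for $r$. In the main term, replacing $P$ by $\bar P$ costs $\prec N^{-\beta}$ by Lemma 9, where now $\beta=1/(d+1)$.

Take expectations and use $\mathbb Eu=v$. This gives
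$$(k\cdot D^2\sigma_N^Wk)\,\hat C(k)\longrightarrow1.\tag{9.2}$$
By (8.2), (9.1) and (9.2), we have $n\cdot D^2\sigma\,n\ge c|n|^2$ for all $n\in\mathbb Z^d$. So $D^2\sigma\ge cI$, which completes the proof of (A). Moreover,
$$N^{-2}\hat C(2\pi n/N)\longrightarrow(4\pi^2\,n\cdot D^2\sigma\,n)^{-1}.\tag{9.3}$$

**Gaussianity.** Let $f=N^{-1-d/2}\,\Pi g(\cdot/N)$ and $X=(f,\psi_0)$. The Malliavin derivative of $X$ at time $-t$ is $\sqrt2\,P_{0,-t}^*f$. Let $X_1$ be the Wiener integral of the deterministic kernel $\sqrt2\,\bar P_t^*f$. It is Gaussian.

By the Gaussian Poincaré inequality and Lemma 9,
$$\mathbb E(X-X_1)^2\le2\int_0^\infty\mathbb E\|(P^*_{0,-t}-\bar P_t^*)f\|_2^2\,dt\prec N^{-2}\int_0^{T_*}(1+t)^{-\beta}dt\prec N^{-2\beta}.$$
So $X$ is asymptotically Gaussian.

If $g$ is a trigonometric polynomial, (9.3) shows that $\operatorname{Var}X$ converges to the value in (B). By (9.1), $\operatorname{Var}X\le C\|g\|_\infty^2$, so the convergence extends to all continuous $g$. Finally, the added noise contributes variance $\|f\|_2^2/s\to0$. With Lemma 1, this proves (B). ∎
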